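\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Av}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\CT}{CT}

\title{From Goldfeld's conjecture to the Kim--Murty conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\E$ be an elliptic curve over $\QQ(T)$. Kim and Murty conjectured that the average rank of the fibers $\E_t$, $|t|\le X$, is the generic rank plus the proportion of fibers whose root number has the opposite parity. For every non-constant $\E$ with a point of order two, we prove this formula for almost all quadratic twists $\E^d$ with $|d|\le \exp((\log X)^{\varepsilon})$. The proof rests on a form of Goldfeld's conjecture that is uniform in the curve. In particular, for a semistable elliptic curve of conductor $N$ with a rational point of order two, ranks $0$ and $1$ each occur half of the time already among the twists with $|d|\le N^{\varepsilon}$.
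\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be an elliptic curve over $\QQ$, with conductor $N$ and root number $w(E)$. For an integer $d\ne0$, let $E^d$ be its quadratic twist by $d$. We write $r_2(E)$ for the corank of the Selmer group $\Sel_{2^\infty}(E)$, so that $\rank E(\QQ)\le r_2(E)$.

Kim and Murty \cite{KM} showed that if $(\log x)^{-1}\sum_{p\le x}a_p\log p/p$ has a limit, then this limit is $1/2$ minus the analytic rank of $E$. They compared this with Nagao's conjecture for an elliptic curve $\E$ over $\QQ(T)$, and were led in \cite[\S4]{KM} to predict that
\begin{equation}\label{KM}
\frac1{2X}\sum_{|t|\le X}\rank \E_t(\QQ)=\rank\E(\QQ(T))+\delta_X(\E)+o(1).
\end{equation}
Here $\delta_X(\E)$ is the proportion of $|t|\le X$ with $w(\E_t)=-(-1)^{\rank\E(\QQ(T))}$, and singular fibers are always omitted. This is a mean value form of Silverman's conjecture that the rank of almost every fiber exceeds the generic rank by at most one.

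For a general $\E$, the left side of \eqref{KM} is not known to be bounded. Michel \cite{Michel} and Silverman \cite{Sil} bounded it under the Riemann hypothesis for the fibers, the Birch and Swinnerton-Dyer conjecture and Tate's conjecture. Unconditional bounds for families with constant torsion are due to Koymans, Pagano and Sofos \cite{KPS} and to Koymans and Smith \cite{KS}.

For $\E=E^T$, the formula \eqref{KM} is Goldfeld's conjecture. Smith \cite{Smith17,Smith22,Smith25} proved that for a \emph{fixed} curve $E$, the corank $r_2(E^d)$ is $0$ for half of all $d$ and $1$ for the other half. The converse theorems of \cite{OAIconv,BT} turn this into a statement about ranks. These results concern $d$ very large in terms of $E$. When $d$ is small compared with $N$, much less is known. For example, the bound of Hoffstein and Kontorovich \cite{HK} for the least $|d|$ with $L(E^d,1)\neq0$ is $N^{1+\varepsilon}$.

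Our aim is to prove Goldfeld's conjecture for twists much smaller than the conductor, and to deduce \eqref{KM} for almost all small twists of an elliptic surface. Let
\begin{equation}\label{surface}
\E:\ y^2=x\bigl(x^2+a(T)x+b(T)\bigr),\qquad a,b\in\ZZ[T],
\end{equation}
be any elliptic curve over $\QQ(T)$ with a point of order two. We show in Theorem \ref{family} that
\[
\sum_{0<|d|\le D}\ \sum_{|t|\le X}\Bigl|\rank \E^d_t(\QQ)-\frac{1-w(\E^d_t)}2\Bigr|=o(DX)
\]
for $\exp((\log X)^{\varepsilon})\le D\le X$, and that the average rank of these curves tends to $1/2$. Nothing is assumed about the degrees or the factorizations of $a$ and $b$. The surface may be non-isotrivial, and the $2$-Selmer ranks of its fibers may be unbounded on average.

We also show, in Theorem \ref{single}, that Goldfeld's conjecture holds in the range $|d|\le N^\varepsilon$ for every semistable $E$ with a rational point of order two. For such curves, the least $|d|$ with $L(E^d,1)\ne0$ is therefore $N^{o(1)}$.

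Two recent preprint results are used as input. One is the quasi-Riemann hypothesis \cite{OAIqrh,Liu}. The other is the converse theorem \cite{OAIconv}, which is needed only to pass from $r_2$ to the Mordell--Weil and analytic ranks.

The idea of summing Cassels--Tate pairings over a cube of twists, and recognizing the sum as a Frobenius symbol, is Smith's \cite{Smith17,Smith22}. For one-dimensional cubes see \cite{Smith16,Morgan}. We use it differently. We do not determine the distribution of any Selmer group. We show instead that a suitably normalized count of Selmer elements of order $2^j$ at most doubles on average when $j$ increases by one, whereas corank two would make it quadruple. The error terms save a power of the primes that vary and lose only $2^{O(\omega(Nd))}$. This is the source of the uniformity.

\section{Preliminaries}

Throughout, $E$ has a rational point of order two. We let $D\to\infty$ and allow $E$ to vary with $D$, subject to
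\begin{equation}\label{range}
\log N\le \exp\bigl((\log D)^{1/3}\bigr).
\end{equation}
We write $\Av$ for an average over a finite set, and $\omega(m)$ for the number of primes dividing $m$.

Let $G$ be the absolute Galois group of $\QQ$, and $G_\Sigma$ its quotient unramified outside $\Sigma$. For each place $v$ we choose a decomposition group $G_v$. For odd $p$ we choose in $G_p$ a Frobenius element $F_p$, and an element $\sigma_p$ of the inertia group $I_p$ that generates tame inertia. Let $\sigma_\infty$ generate $G_\infty$, and let $\sigma_2\in G_2$ fix $\sqrt{-1}$ and move $\sqrt2$.

We recall the quasi-Riemann hypothesis. It was proved for Dirichlet $L$-functions in \cite{OAIqrh} and extended to all number fields by Liu \cite{Liu}. We need it only for fields of bounded degree.

\begin{theorem}\label{qrh}
There is $\vartheta<1$ such that no Hecke $L$-function of finite order over a number field vanishes in $\mathrm{Re}(s)>\vartheta$.
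\end{theorem}

Put $P_0=\exp(\sqrt{\log D})$ and $\lambda=1+1/\log D$. A \emph{block} is the set of primes $p\nmid N$ in an interval $(P,\lambda P]$, where $P=P_0\lambda^k\le D$ and $k\ge0$ is an integer.

\begin{lemma}\label{cheb}
Fix $B$. There are $\delta>0$ and a choice of the $G_p,\sigma_p,F_p$ with the following property. If $L/\QQ$ is Galois of degree at most $B$ and absolute discriminant at most $(ND)^B$, and $g\in\Gal(L/\QQ)$, then the proportion of primes of any block with $F_p|_L=g$ is $[L:\QQ]^{-1}+O_B(P^{-\delta})$.
\end{lemma}

\begin{proof}
By Theorem \ref{qrh} and the explicit formula \cite{LO}, the Chebotarev theorem for $L$ holds with error $O_B(P^{\vartheta}\log^2(ND))$. Since $\log(ND)=P_0^{o(1)}$, this gives the assertion for conjugacy classes.

Now conjugate the triples $(G_p,\sigma_p,F_p)$ by independent Haar random elements of $G$. For given $L$, $g$ and block, Hoeffding's inequality shows that the count differs from its mean by more than $P^{3/4}$ with probability $O(e^{-\sqrt P})$. There are $(ND)^{O_B(1)}$ such triples by \cite{Schmidt}, so one choice works for all of them.
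\end{proof}

A \emph{box} is a set of integers $d=d_0p_1\cdots p_n$, where $d_0$ is fixed and has no prime factor above $P_0$, and the $p_i$ run over $n$ distinct blocks. For some absolute $c>0$, all but $O(D(\log D)^{-c})$ of the integers $0<|d|\le D$ lie in a box contained in $[-D,D]$ for which
\begin{equation}\label{box}
n\ge\tfrac14\log\log D,\qquad \omega(d)\le(\log D)^{1/3}.
\end{equation}
Indeed, we may discard the $d$ with two prime factors in one block, those sharing a prime above $P_0$ with $N$, and those with $|d|>D\lambda^{-\sqrt{\log D}}$. The conditions \eqref{box} then follow from the standard bounds $\Av\,2^{-n}\ll(\log D)^{-1/4}$ and $\Av\,\omega(d)\ll\log\log D$. To \emph{freeze} a prime $p_i$ means to fix it and absorb it into $d_0$.

\medskip
Let $\cF$ be the free pro-$2$ group on the symbols $\sigma_v$. It maps onto the maximal pro-$2$ quotient of $G$, and we lift each $F_p$ to $\cF$. Let $\Sigma$ be a finite set of places containing $2$ and $\infty$. By \cite[Chapter 11]{Koch}, the maximal pro-$2$ quotient of $G_\Sigma$ is the quotient of $\cF$ by the relators
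\begin{equation}\label{relators}
\sigma_p\ \ (p\notin\Sigma),\qquad \sigma_\infty^2,\qquad r_p=F_p\sigma_pF_p^{-1}\sigma_p^{-p}\ \ (p\in\Sigma\text{ odd}).
\end{equation}
The relation at $2$ is redundant, by reciprocity. All our Galois actions have pro-$2$ image and are ramified at finitely many places. A cocycle on $G$ is thus determined by its values at the $\sigma_v$. Conversely, any finitely supported choice of these values defines a cocycle on $\cF$.

Cochains are continuous and normalized, and $\partial$ is the coboundary. We write $\inv_v$ for the isomorphism $H^2(G_v,\FF_2)\to\FF_2$.

\begin{lemma}\label{local}
Let $p$ be odd, and let $z$ be a $2$-cocycle on $G_p$ with values in $\FF_2$. If $z(g,\tau)=0$ for all $g\in G_p$ and $\tau\in I_p$, then $\inv_p(z)=z(\sigma_p,F_p)$.
\end{lemma}

\begin{proof}
Form the central extension with $[g][h]=z(g,h)[gh]$. The map $\tau\mapsto[\tau]$ splits it over $I_p$, and $[F_p]^{-1}[\tau][F_p]=z(\tau,F_p)[F_p^{-1}\tau F_p]$. The only other splitting over $I_p$ differs by a character invariant under $F_p$. So the extension splits over $G_p$ exactly when the character $z(\cdot,F_p)$ of $I_p$ is trivial.
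\end{proof}

Let $T$ be the $2$-adic Tate module of $E$, and let $W=E[2^\infty]$. We identify $W[2^j]$ with $T/2^j$. Put $M=E[2]$, with Weil pairing $\langle\ ,\ \rangle$ valued in $\FF_2$. Then $\QQ(M)=\QQ(\sqrt\Delta)$, where $\Delta$ is the discriminant of $E$. Let $G_M$ be the subgroup of $G$ fixing this field. For $E^d$ we use the same groups $T$, $W$ and $M$, with the action multiplied by the quadratic character $\chi_d$. Put
\[
\cS_j=\cS_j(d)=\Sel_{2^\infty}(E^d)[2^j].
\]

A \emph{twisting prime} is a prime $p\nmid 2N$ that divides $d$ exactly once. At such a prime, $\sigma_p$ acts on $W$ as $-1$, and the Selmer condition says that a cocycle is a coboundary in $W$ on $G_p$. We call $p\nmid 2N$ \emph{admissible} if $F_p$ generates $G/G_M$. At an admissible twisting prime $p$ we have $W^{G_p}=M^G$. Hence each class in $\cS_j$ has a unique $W$-valued representative that vanishes on $G_p$, and this representative takes values in $W[2^j]$.

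We recall the Cassels--Tate pairing; see \cite[I.6]{Milne} and \cite{MS}. Let $\psi$ and $c$ be cocycles on $G_\Sigma$ representing elements of $\Sel_{2^j}(E^d)$ and $\Sel_2(E^d)$, where $\Sigma$ contains $\infty$ and the primes dividing $2Nd$. Fix a section $s\colon T/2^j\to T$ with $s(0)=0$. For $v\in\Sigma$, lift $\psi|_{G_v}$ to a $T$-valued cocycle $\psi_v$ in the Kummer image. Define $M$-valued cochains
\begin{equation}\label{theta}
\theta=2^{-j}\partial(s\psi),\qquad e_v=2^{-j}(s\psi-\psi_v).
\end{equation}
Then $\partial e_v=\theta$ on $G_v$. As $H^3(G_\Sigma,\FF_2)=H^3(G_\infty,\FF_2)$, there is a cochain $\epsilon$ on $G_\Sigma$ with $\partial\epsilon=\theta\cup c$. The pairing is
\begin{equation}\label{CT}
\CT(\psi,c)=\sum_{v\in\Sigma}\inv_v(e_v\cup c+\epsilon).
\end{equation}
It factors through $\cS_j\times\cS_1$, and its left kernel is $2\cS_{j+1}$. Therefore
\begin{equation}\label{halves}
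\#\{\psi'\in\cS_{j+1}:2\psi'=\psi\}=\sum_{c\in\cS_1}(-1)^{\CT(\psi,c)}.
\end{equation}

We call $a\in\cS_1$ \emph{generic} if it is not killed by any rational $2$-isogeny. Let $g_j(d)$ be the number of $\psi\in\cS_j$ for which $2^{j-1}\psi$ is generic.

\begin{lemma}\label{generic}
Suppose that $r=r_2(E^d)\ge1$. After replacing $E$ by one of the at most eight curves isogenous to it, we have $g_k(d)\ge 2^{(k-2)r}|\cS_1(d)|$ for all $k\ge2$.
\end{lemma}

\begin{proof}
Take an element $\alpha$ of the Tate module of $\Sel_{2^\infty}(E^d)$ whose image $a\in\cS_1$ is non-zero. If a $2$-isogeny $\phi$ kills $a$, then $\phi\alpha=2\alpha'$ and $\hat\phi\alpha'=\alpha$. We replace $\alpha$ by $\alpha'$, whose image is not killed by $\hat\phi$. The composite of the isogenies used in this process is cyclic. A curve over $\QQ$ has at most eight rational cyclic subgroups \cite{Kenku}, so the process stops at a generic class $a$.

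Since $a$ is divisible, there are $|\cS_{k-1}|\ge 2^{(k-2)r}|\cS_1|$ classes $\psi$ with $2^{k-1}\psi=a$.
\end{proof}

\section{The Cassels--Tate pairing and higher descents}

Fix $j\ge1$. Implied constants may depend on $j$. Let $\Sigma$ consist of $\infty$ and the primes dividing $2Nd_0$. Let $X_1,\dots,X_j$ be the sets of admissible primes in distinct blocks, lying above $P\ge P_0$ and disjoint from $\Sigma$. To $x=(p_1,\dots,p_j)\in\prod X_i$ we attach the twist by $d=d_0p_1\cdots p_j$, and we assume $|d|\le D$.

A \emph{cube} is a subset $\prod\{p_i,p_i'\}$ with $p_i\ne p_i'$. A set is \emph{closed} if it contains every cube of which it contains all vertices but one. Intersections of closed sets are closed. A set defined by a condition on fewer than $j$ coordinates is closed.

A \emph{datum} consists of the following.
\begin{itemize}
\item Classes for $p_1,\dots,p_j$ in $\QQ_v^\times/\QQ_v^{\times2}$, for each $v\in\Sigma$. These fix the twisted action of $G_v$ and the Selmer condition at $v$.
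\item For each $v\in\Sigma$, a cocycle $\xi_v\colon G_v\to T/2^j$ satisfying the Selmer condition.
\item A cocycle $c\colon G_\Sigma\to M$ satisfying the Selmer conditions at $\Sigma$.
\end{itemize}
There are $2^{O(|\Sigma|)}$ data. Given one, let $\psi_x\colon\cF\to T/2^j$ be the cocycle, for the action twisted by $d$, that sends $\sigma_v$ to $\xi_v(\sigma_v)$ for $v\in\Sigma$ and all other generators to $0$.

Let $Z$ be the set of $x$ with the prescribed local classes such that $c(F_{p_i})=0$ for all $i$, and $\psi_x$ is a cocycle on $G$ with restrictions $\xi_v$. Let $Z^\circ\subset Z$ be the subset where $\psi_x$ also satisfies the Selmer conditions at $p_1,\dots,p_j$. For $x\in Z$, the reduction $a=\psi_x\bmod 2$ is a cocycle on $G_\Sigma$ that does not depend on $x$. We call $(a,c)$ \emph{non-degenerate} if there are $\tau,\tau'\in G_M$ with
\begin{equation}\label{nondeg}
\langle a(\tau),c(\tau')\rangle+\langle a(\tau'),c(\tau)\rangle=1.
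\end{equation}

\begin{theorem}\label{cancel}
Suppose that $(a,c)$ is non-degenerate. Let $Z'$ be a closed set, with $Z'=X_1$ if $j=1$. Then, for some $\delta>0$ depending only on $j$,
\[
\Av_x\,\one_{Z^\circ\cap Z'}(x)\,(-1)^{\CT(\psi_x,c)}\ll 2^{O(|\Sigma|)}P^{-\delta}.
\]
\end{theorem}

\begin{proof}
\emph{Step 1: $Z$ is closed if $j\ge2$.} Lift the values of $\psi_x$ at the generators to $T$, independently of $x$. By the cocycle rule, for each $g\in\cF$ the function $x\mapsto\psi_x(g)$ on a cube $\{\pm1\}^j$ is a combination of characters of the cube, with coefficients in $T$. Its alternating sum is therefore $0$ modulo $2^j$.

So $\psi_x$ at one vertex is a signed sum of its values at the other vertices, and the signs add up to $1$. If the other vertices lie in $Z$, then $\psi_x$ factors through $G$ and has the restrictions $\xi_v$. The remaining conditions involve one coordinate each.

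\emph{Step 2: removing the Selmer conditions at the $p_i$.} For $x\in Z$, form $\theta_x$ and $e_v$ $(v\in\Sigma)$ as in \eqref{theta}. Choose $\epsilon_x$ with $\partial\epsilon_x=\theta_x\cup c$, unramified outside $\Sigma$ and the $p_i$. Since $\psi_x|_{G_v}=\xi_v$, we may take $e_v$ independent of $x$. Note that $c$ vanishes on each $G_{p_i}$. For $m=(m_i)\in(M^G)^j$, put
\[
B_m(x)=\sum_{v\in\Sigma}\inv_v(e_v\cup c+\epsilon_x)+\sum_{i=1}^j\inv_{p_i}(\epsilon_x+\theta_x\cup m_i).
\]
The group $H^2(G_{p_i},T)$ is dual to $M^G$. It is killed by $2$, so it injects into $H^2(G_{p_i},M)$. Hence $\psi_x$ satisfies the Selmer condition at $p_i$ exactly when $\theta_x$ is trivial there. By local duality and \eqref{CT},
\[
\one_{Z^\circ}(x)(-1)^{\CT(\psi_x,c)}=\one_Z(x)\,\Av_m(-1)^{B_m(x)}.
\]
We fix $m$ from now on.

\emph{Step 3: extending $c$ over a cube.} Write $x=(y,p)$, where $y=(p_1,\dots,p_{j-1})$. Let $Y\cong\{\pm1\}^{j-1}$ be a cube in the variable $y$. Let $R$ be the ring of functions $Y\to\ZZ_2$ spanned by the characters of $Y$, and let $\nu\in R$ be the sum of all the characters. By Fourier inversion, every $f\colon Y\to T$ satisfies
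\begin{equation}\label{fourier}
2^{j-1}f\in T\otimes R,\qquad 2^{j-1}f\equiv\nu\sum_{y\in Y}f(y)\pmod{2T\otimes R}.
\end{equation}
An element $g\in G$ acts on $R$ as multiplication by $y\mapsto\chi_{p_1\cdots p_{j-1}}(g)$. Put $M_Y=M\otimes R$. We extend the Weil pairing to a $G$-invariant pairing on $M_Y$ by making the characters orthonormal. Evaluation at any vertex gives the same map $\pi\colon M_Y\to M$. We have $\nu u=\nu\pi(u)$ and $\langle\nu u_0,u\rangle=\langle u_0,\pi(u)\rangle$ for $u_0\in M$ and $u\in M_Y$.

We claim that the $y$ occurring in $Z$ can be colored with $2^{O(|\Sigma|)}$ colors so that every monochromatic cube $Y$ carries a cocycle $\tilde c\colon G\to M_Y$, unramified outside $\Sigma$ and the primes of $Y$, with
\begin{equation}\label{ctilde}
\pi\tilde c=c,\qquad \tilde c|_{G_v}=c\otimes1\ \ (v\in\Sigma),\qquad (\tilde c+\partial m_i)(\sigma_q)=0\ \ (q\in\{p_i,p_i'\},\ i<j).
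\end{equation}
Here $m_i$ means $m_i\otimes1$.

To see this, lift $m_i$ to $\hat m_i\in T$. Let $c_y\colon\cF\to T$ be the cocycle, for the twist by $d_0p_1\cdots p_{j-1}$, that sends $\sigma_v$ to a fixed lift of $c(\sigma_v)$ for $v\in\Sigma$, sends $\sigma_{p_i}$ to $2\hat m_i$ for $i<j$, and sends the other generators to $0$. Then $c_y\equiv c\pmod 2$. For each $v\in\Sigma$, choose at most four elements of $\cF$ lifting generators of the image of $G_v$, including $\sigma_v$, and $F_v$ if $v$ is odd. We color $y$ by the values modulo $2^j$ of $c_y$ at these elements and at $r_{p_1},\dots,r_{p_{j-1}}$.

Let $Y$ be monochromatic. Twice the indicator function of a face of codimension one lies in $R$. So $(c_y)_{y\in Y}$ takes values in $T\otimes R$ at the generators, and hence everywhere. Let $\tilde c$ be its reduction modulo $2$. It satisfies \eqref{ctilde} on $\cF$, the middle condition by \eqref{fourier}. In particular it kills the relators \eqref{relators} at $\Sigma$.

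Now let $q$ be a prime of $Y$ in direction $i$. If $q$ does not occur in $y$, then $c_y(r_q)=0$. If it does, then $c_y+\partial\hat m_i$ vanishes at $\sigma_q$, so
\[
c_y(r_q)=2(c_y+\partial\hat m_i)(F_q)\in4T.
\]
This value is constant modulo $2^j$ on that face. Thus $\tilde c(r_q)=0$, and the claim follows from \eqref{relators}.

\emph{Step 4: a reciprocity law.} Let $Y$ be monochromatic, and suppose $Y\times\{p\}\subset Z$. Put $\Psi_p=(s\psi_{y,p})_{y\in Y}$. By Step 1 and \eqref{fourier}, this cochain on $G$ takes values in $T\otimes R$. Its reduction $\tilde a\colon G\to M_Y$ is the cocycle that sends $\sigma_v$ to $a(\sigma_v)\otimes1$ for $v\in\Sigma$ and the other generators to $0$. So $\tilde a$ does not depend on $p$. Moreover $\pi\tilde a=a$, and $\tilde a|_{G_v}=a\otimes1$ for $v\in\Sigma$.

The class of $\tilde a\cup\tilde c$ is trivial at $v\in\Sigma$, because the Selmer condition is isotropic. At a prime $q$ of $Y$ it equals the class of $\tilde a\cup(\tilde c+\partial m_i)$, which is trivial by Lemma \ref{local}. Hence $\tilde a\cup\tilde c=\partial\gamma$ for a cochain $\gamma\colon G\to\FF_2$ unramified outside $\Sigma$ and the primes of $Y$. Adding a quadratic character, we arrange that $\gamma(\sigma_q)=0$ at the primes of $Y$. Put $\gamma_Y=\gamma+\tilde a\cup m_j$. We claim that if $Y\times\{p,p'\}\subset Z$, then
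\begin{equation}\label{reciprocity}
\sum_{x\in Y\times\{p,p'\}}B_m(x)=\gamma_Y(F_p)+\gamma_Y(F_{p'}).
\end{equation}

Let $\chi\colon G\to\FF_2$ be the character of $\QQ(\sqrt{pp'})$. Let $\theta=\sum_x\theta_x$, summed over the cube, and let $\Phi=\frac12(\Psi_p-\Psi_{p'})\bmod2$. By \eqref{fourier}, the coboundary of $\Psi_p$, for its own twisted action, is $2\nu\sum_y\theta_{y,p}$ modulo $4T\otimes R$. The same holds for $p'$, and the two actions differ by $(-1)^\chi$. Therefore
\[
\partial\Phi=\nu\theta+\chi\cup\tilde a.
\]
It follows that $\epsilon^*=\Phi\cup\tilde c+\chi\cup\gamma$ satisfies $\partial\epsilon^*=\theta\cup c=\partial\sum_x\epsilon_x$.

In $B_m(x)$ we may extend the second sum to all $2j$ primes of the cube, since the added terms are unramified. On summing over $x$, the terms $e_v\cup c$ cancel. The local invariants of a global $2$-cocycle add up to zero, so we may replace $\sum_x\epsilon_x$ by $\epsilon^*$. Both $\Phi$ and $\chi$ vanish on $G_v$ for $v\in\Sigma$. So the left side of \eqref{reciprocity} is $\sum_q\inv_q(\epsilon^*+\theta\cup m_i)$, where $q$ runs over the primes of the cube and $i$ is the direction of $q$.

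Adding $\partial(\Phi\cup m_i)$ turns the cocycle at $q$ into
\[
\Phi\cup(\tilde c+\partial m_i)+\chi\cup(\gamma+\tilde a\cup m_i).
\]
Both second factors vanish on $I_q$, and $\Phi(\sigma_q)=0$. By Lemma \ref{local}, the invariant is $\chi(\sigma_q)\,(\gamma+\tilde a\cup m_i)(F_q)$. Only $q=p$ and $q=p'$ contribute, and \eqref{reciprocity} follows.

\emph{Step 5: the symbols have mean zero.} Let $y^*,y^0,y^1$ have $3(j-1)$ distinct coordinates. For $e\in\{0,1\}^{j-1}$, let $Y_e$ be the cube with opposite vertices $y^*$ and $y^e=(y_i^{e_i})_i$. Suppose that Step 4 applies to every $Y_e$, and put $h=\sum_e\gamma_{Y_e}$. This function factors through a Galois group of order $O(1)$, unramified outside $\Sigma$ and these primes. So Lemma \ref{cheb} applies to it.

Take $\tau,\tau'$ as in \eqref{nondeg}. Multiplying them by suitable $\sigma_q$, we may assume that they lie in the subgroup $H$ acting trivially on every $M_{Y_e}$. On $H$, each $\tilde a$ and $\tilde c$ is a $G$-equivariant homomorphism. Write $y^1=(q_1,\dots,q_{j-1})$, and put
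\[
\tau''=[\sigma_{q_1},[\dots,[\sigma_{q_{j-1}},\tau']\dots]],\qquad z=[\tau,\tau''].
\]
The operator $\prod_i(\sigma_{q_i}-1)$ acts on $M_{Y_e}$ as $\nu$ if $y^e=y^1$, and as $0$ otherwise. In the first case $\tilde a(\tau'')=\nu a(\tau')$ and $\tilde c(\tau'')=\nu c(\tau')$, and in the second both vanish. Since
\[
\gamma(z)=\langle\tilde a(\tau),\tilde c(\tau'')\rangle+\langle\tilde a(\tau''),\tilde c(\tau)\rangle,
\]
we get $\gamma(z)=1$ for exactly one $e$. Also $z\in H$, and every $\tilde a$ and $\tilde c$ vanishes at $z$. Hence $h(gz)=h(g)+1$ for all $g\in G$. As $z\in G_M$, Lemma \ref{cheb} gives
\begin{equation}\label{meanzero}
\Av_{p\in X_j}(-1)^{h(F_p)}\ll P^{-\delta}.
\end{equation}

\emph{Step 6: conclusion.} Suppose first that $j=1$. Then $Z$ is empty, or is defined by $c(F_p)=0$ and by the local classes of $p$. We expand the latter conditions into $2^{O(|\Sigma|)}$ quadratic characters. These characters and $c$ are unchanged by $g\mapsto gz$. So the theorem follows from \eqref{reciprocity} and the argument for \eqref{meanzero}.

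Now let $j\ge2$. Let $Z_1$ be the part of $Z\cap Z'$ where $y$ has a given color. This set is closed. It suffices to show that $f=\one_{Z_1}(-1)^{B_m}$ has average $O(P^{-\delta})$, for a smaller $\delta$. We use the box norm
\[
\|f\|^{2^j}=\Av_{y^0,y^1}\Bigl|\Av_p\prod_ef(y^e,p)\Bigr|^2.
\]
By the Cauchy--Schwarz inequality, $|\Av\, ff_1\cdots f_j|\le\|f\|$ whenever $|f_i|\le1$ and $f_i$ does not depend on the $i$th variable \cite[Appendix B]{GT}.

For a cube $Y$ with opposite vertices $y^*$ and $y$, let $\mathcal P(Y)$ be the set of $p$ with $Y\times\{p\}\subset Z_1$. Put $\Gamma_{y^*}(y,p)=(-1)^{\gamma_Y(F_p)}$ if $\mathcal P(Y)\neq\emptyset$. Put $\Gamma_{y^*}(y,p)=0$ if $\mathcal P(Y)$ is empty, or if $y$ and $y^*$ share a coordinate. By \eqref{reciprocity},
\[
\|f\|^{2^j}\le\Av_{y^*,y}\bigl|\Av_p\one_{\mathcal P(Y)}(p)\,\Gamma_{y^*}(y,p)\bigr|+O(P^{-1/2}).
\]
Suppose that $\mathcal P(Y)\ne\emptyset$. Since $Z_1$ is closed, $p\in\mathcal P(Y)$ exactly when $(y',p)\in Z_1$ for every vertex $y'\neq y$ of $Y$. For fixed $y^*$, each of these conditions omits a coordinate of $y$. The sign needed to remove the absolute value omits $p$. Hence
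\[
\|f\|^{2^j}\le\Av_{y^*}\|\Gamma_{y^*}\|+O(P^{-1/2}).
\]
Finally, $\|\Gamma_{y^*}\|^{2^j}\ll P^{-2\delta}+P^{-1/2}$ by \eqref{meanzero}, and $|\Av f|\le\|f\|$.
\end{proof}

We now turn to the degenerate pairs. Let $\cL_v\subset H^1(G_v,M)$ be the Selmer condition for $E^d$. For a non-zero $t\in M^G$, put
\[
K_v=\{\beta\in H^1(G_v,\FF_2):\ t\beta\in\cL_v\text{ and }\beta\in\langle t,\cL_v\rangle\}.
\]
We identify quadratic characters with square classes. We call $d$ \emph{exceptional} for $E$ if, for some $t$, a class $\beta\in\QQ^\times/\QQ^{\times2}$ other than $1$ and $\Delta$ lies in every $K_v$. Otherwise $d$ is \emph{regular}.

\begin{theorem}\label{moments}
Fix $k\ge3$, and put $J=k4^{k+2}$. Let $d=d_0p_1\cdots p_J$, where $|d|\le D$ and the $p_i$ run over the admissible primes of distinct blocks above $P\geq P_0$, which contain no divisor of $d_0$. Suppose that $d_0$ has an admissible twisting prime $p_0$, and that $\omega(Nd_0)=o(\log P)$. Then, with an absolute constant $C$,
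\[
\Av\,\frac{g_3(d)}{|\cS_1(d)|}\le C+o(1),\qquad
\Av\,\one_{d\ \mathrm{regular}}\frac{g_k(d)}{|\cS_1(d)|}\le 2^{k-3}C+o(1).
\]
\end{theorem}

\begin{proof}
Let $1\le j<k$. By \eqref{halves},
\begin{equation}\label{recursion}
g_{j+1}(d)=\sum_{\substack{\psi\in\cS_j\\ 2^{j-1}\psi\text{ generic}}}\ \sum_{c\in\cS_1}(-1)^{\CT(\psi,c)}.
\end{equation}

\emph{Choice of representatives.} Represent $\psi$ and $c$ by the cocycles that vanish on $G_{p_0}$. We have $c|_{G_{p_i}}=\partial w_i'$ for a unique $w_i'\in W[4]/M^G$. The \emph{label} of $(\psi,c)$ is the list of pairs $(\psi(\sigma_{p_i}),w_i')$, $i\le J$. Each entry has at most $4^{j+2}$ possible values, so some entry occurs $j$ times. For each label we choose $j$ such indices, and write the common entry as $(-2w,w')$ with $w,w'\in W$. Put
\[
\psi^*=\psi-\partial w,\qquad c^*=c-\partial w',\qquad a^*=2^{j-1}\psi^*.
\]
The Selmer condition at a chosen $p_i$ shows that $2^jw$ and $2w'$ lie in $W^{G_{p_i}}=M^G$. So $\psi^*$ and $c^*$ take values in $W[2^j]$ and $M$. At the chosen indices, $\psi^*(\sigma_{p_i})=0$ and $c^*|_{G_{p_i}}=0$. We split \eqref{recursion} according to whether $(a^*,c^*)$ is degenerate.

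\emph{The degenerate terms.} At a chosen $p_i$, the cocycle $a^*$ is a coboundary in $M$. Since $G=G_MG_{p_i}$, it is cohomologous to a cocycle with values in $a^*(G_M)$. Genericity therefore forces $a^*(G_M)=M$.

Suppose that $(a^*,c^*)$ is degenerate. The image of $G_M$ in $M^2$ is then isotropic for the form \eqref{nondeg}. So it is the graph of a $G$-endomorphism $\eta$ of $M$ of trace zero. As $H^1(G/G_M,M)=0$, the cocycle $c^*$ is cohomologous to $\eta a^*$. For a given $\psi$ there are at most $16$ possible $a^*$ and $8$ possible $\eta$. Hence there are at most $128g_j(d)$ degenerate terms.

If $\eta\ne0,1$, then $\eta$ or $\eta+1$ equals $t\langle t,\cdot\rangle$ for some non-zero $t\in M^G$. In that case $\beta=\langle t,a^*\rangle$ shows that $d$ is exceptional. So for regular $d$ there are at most $2g_j(d)$ degenerate terms.

\emph{The non-degenerate terms.} Let $U_j(d)$ be their sum. Fix a label, freeze the $J-j$ primes not chosen, and sort the pairs $(\psi^*,c^*)$ by their datum. The remaining requirements of the label concern restrictions to $G_v$ with $v\in\Sigma$, so they depend only on the datum. So does genericity. Indeed, it says that no $a^*+\partial u$ with $u\in W[4]$ takes values in a $G$-stable line, and this can be tested at the generators $\sigma_v$. Thus $U_j$ is a sum of $2^{O(|\Sigma|)}$ functions of the kind estimated in Theorem \ref{cancel}, and $2^{O(|\Sigma|)}P^{-\delta}=o(1)$.

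Let $s_0(d)$ be the least value of $|\cS_1|$ among the twists whose primes $p_1,\dots,p_J$ have the same classes as those of $d$ at all primes dividing $2Nd_0$. Two such twists have the same Selmer conditions outside $2J$ primes, so $1\le|\cS_1|/s_0\le2^{4J}$. The weight $1/s_0$ depends only on the datum. Hence
\[
\Av\,g_{j+1}/s_0\le128\,\Av\,g_j/s_0+o(1).
\]
We apply this with $j=1,2$, after freezing all but $3\cdot4^5$ of the primes. Since $g_1\le|\cS_1|$, the first assertion follows.

For the second assertion it is enough to prove that
\begin{equation}\label{weighted}
\Av\,\one_{d\ \mathrm{regular}}\,U_j(d)/|\cS_1(d)|=o(1)\qquad(j\ge3).
\end{equation}
The ratio $|\cS_1|/s_0$ is one of $4J+1$ powers of two. By interpolation, its reciprocal is a fixed polynomial in it. So we may replace $1/|\cS_1|$ in \eqref{weighted} by $s_0^{-l-1}|\cS_1|^l$, with $0\le l\le4J$.

Fix a label and a datum as before. Prescribe also the Legendre symbols among the $j$ varying primes, and the groups $K_{p_i}$, written in the basis consisting of $p_i$ and a non-residue. This divides the points with the given local classes into $O(1)$ sets. They are closed, as $j\ge3$, and regularity is constant on each.

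On such a set, write $|\cS_1|=\sum_u\one_{V_u}$. Here $u$ runs over the assignments of values in $M$ to the $\sigma_v$ $(v\in\Sigma)$ and to the $\sigma_{p_i}$. The set $V_u$ consists of the points at which the resulting cocycle on $\cF$ is a Selmer cocycle vanishing on $G_{p_0}$. This cocycle is a sum of terms that depend on one coordinate each. So at any vertex of a two-dimensional face, it is the sum of the cocycles at the other three. To check the condition at $p_i$, we use a face on which $p_i$ is constant, which exists since $j\ge3$. Thus $V_u$ is closed.

Consequently $|\cS_1|^l$ is a sum of $2^{O(|\Sigma|)}$ indicator functions of closed sets, and \eqref{weighted} follows from Theorem \ref{cancel}.
\end{proof}

It remains to show that exceptional twists are rare. For $m\neq0$, consider the subgroups of $\QQ^\times/\QQ^{\times2}$ that consist of products of odd primes dividing $m$, and whose image in $\QQ_p^\times/\QQ_p^{\times2}$ has order at most $2$ for every odd $p\mid m$. Let $\kappa(m)$ be the largest dimension of such a subgroup. For a prime $p$ we have $\kappa(m)\le\kappa(mp)\le\kappa(m)+1$. Let $A$ be the product of the primes at which $E$ has additive reduction.

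\begin{lemma}\label{rare}
Consider a box satisfying \eqref{box}. Suppose that $\omega(Nd)=o(\log P)$, and that the number of its blocks above $P$ tends to infinity. Then the proportion of $d$ in the box that are exceptional and satisfy $\kappa(Ad)\le(\log\log D)^{2/3}$ is $o(1)$.
\end{lemma}

\begin{proof}
Fix $t$. Let $\phi\colon E\to E'$ have kernel $\langle t\rangle$, and let $\Delta'$ be the discriminant of $E'$. Let $p$ be odd and $\beta\in K_p$. Write $\beta=\langle t,a\rangle$ and $b=t\beta$, with $a$ and $b$ Selmer cocycles on $G_p$. We make three local observations.

(i) The group $K_p$ is isotropic for the Hilbert symbol, because $\cL_p$ is isotropic. So $|K_p|\le2$, and $\beta$ is unramified if $p\equiv3\pmod4$.

(ii) If $p\nmid Ad$, then $\beta$ is unramified. Indeed, $a(\sigma_p)$ and $b(\sigma_p)$ lie in the reduction of $T\cap(\sigma_p-1)(T\otimes\QQ)$, which has dimension at most one. So $\beta(\sigma_p)=\langle b(\sigma_p),a(\sigma_p)\rangle=0$.

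(iii) Call a twisting prime $p$ \emph{special} if $(\Delta/p)\ne(\Delta'/p)$, or if both symbols are $1$ and $p\equiv3\pmod 4$. Then $K_p=0$. To see this, write $a=\partial w_1$ and $b=\partial w_2$ with $w_1,w_2\in W$. Suppose that $(\Delta'/p)=1$. Then $2w_1\in\langle t\rangle$, either because $M^{G_p}=\langle t\rangle$ or by (i). So $\phi w_1\in E'[2]$ is fixed by $G_p$, and $\beta=0$. Suppose instead that $(\Delta'/p)=-1$. The fixed point $\phi w_2$ then lies in the kernel of $\hat\phi$. So $w_2\in M=M^{G_p}$, and $b=0$.

Being special depends only on the image of $F_p$ in $H=\Gal(\QQ(\sqrt{-1},\sqrt\Delta,\sqrt{\Delta'})/\QQ)$. Every non-trivial element of $H$ that fixes $\sqrt\Delta$ is special. Also $H$ has at least one special element, for otherwise $\Delta$ and $\Delta'$ would both be $-1$ modulo squares. This is impossible, since for $y^2=x(x^2+ux+v)$ they are $u^2-4v$ and $v$.

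Fix the images in $H$ of all the primes of the box. Outside a proportion $o(1)$, each element of $H$ occurs at least $n/10$ times, and at least once above $P$. This rules out every $\beta$ in $\langle-1,\Delta,\Delta'\rangle$ other than $1$ and $\Delta$. Freeze the primes that are not special, and write $d=d_0q_1\cdots q_r$ with $q_1>P$ and $r\gg\log\log D$. We may assume $\kappa(Ad_0)\le(\log\log D)^{2/3}$.

Let $\ell$ be the list of the square classes of $d$ at the places dividing $2Nd_0\infty$. Apply Lemma \ref{cheb} to $q_1$ and to $2^{O(\omega(Nd))}$ quadratic characters. It shows that $\ell$ is independent of $(q_2,\dots,q_r)$, up to $o(1)$ in total variation.

By (ii) and (iii), a class $\beta$ that lies in every $K_v$ is composed of $-1$ and primes dividing $2Ad_0$. By (i), it lies in a group that depends only on $\ell$ and has dimension at most $\kappa(Ad_0)+2$. A given $\beta\notin\langle-1,\Delta,\Delta'\rangle$ is a square at all of $q_2,\dots,q_r$ with probability at most $(2/3)^{r-1}$. Summing over $\beta$ gives $o(1)$.
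\end{proof}

\begin{lemma}\label{kappa}
Fix a non-zero $h\in\ZZ[T]$. Let $D\le X$, and put $L=\log\log X$. Then $\kappa(dh(t))\le 2L^{3/5}$ for all but $o(DX)$ of the pairs with $0<|d|\le D$ and $|t|\le X$.
\end{lemma}

\begin{proof}
On average, $dh(t)$ has $O(L)$ prime factors, of which $O(\log L)$ lie outside $I=[e^{L^5},X^{1/L^2}]$. We may therefore assume that it has at most $L^2$ prime factors, and ignore those outside $I$.

Suppose that there is a subgroup of dimension $k=\lceil L^{3/5}\rceil$ as in the definition of $\kappa$. Let $p_1,\dots,p_r\in I$ be the primes at which it is ramified. Its exponent vectors lie in the kernel of an $r\times r$ matrix $\Lambda$ over $\FF_2$, whose entries off the diagonal are the symbols $(p_l/p_i)$, written additively.

Fix the diagonal and the residues of the $p_i$ modulo $4$, and let the entries above the diagonal be uniformly random. They determine the remaining entries by quadratic reciprocity. A $k$-dimensional subspace is the graph of a map defined on a set $Q$ of $k$ coordinates, so there are at most $2^{r+k(r-k)}$ of them. If a given one lies in the kernel, then the block $\Lambda_{Q^c,Q^c}$ determines first $\Lambda_{Q^c,Q}$ and then $\Lambda_{Q,Q}$. This has probability at most $2^{-k(r-k)-k(k-1)/2}$. Allowing every diagonal, the probability of corank at least $k$ is at most $4^r2^{-k(k-1)/2}$.

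Since $p_1\cdots p_r\le X$, the proportion of pairs with $p_1\cdots p_r\mid dh(t)$ is $O\bigl(\prod_i(\deg h+1)/p_i\bigr)$. A non-trivial product of the symbols $(-1/p_i)$ and $(p_l/p_i)$, $i<l$, is a non-principal character in one of the primes, of modulus at most $4X$. By Theorem \ref{qrh}, its sum over $I$ with weight $1/p$ is $O(e^{-\delta L^5})$. There are $2^{O(L^4)}$ such products. So the proportion of pairs in question is
\[
\ll o(1)+2^{-k(k-1)/2}\sum_{r}\frac{O(L)^r}{r!}=o(1).\qedhere
\]
\end{proof}

\section{The Kim--Murty conjecture and related works}

Two known theorems connect $r_2$ with the root number and the rank. The first is due to Monsky \cite{Monsky}. The second is proved in \cite{OAIconv}; see also Burungale and Tian \cite{BT} for corank zero.

\begin{theorem}\label{known}
Let $E/\QQ$ have a rational point of order two.
\begin{enumerate}
\item We have $(-1)^{r_2(E)}=w(E)$.
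\item If $r_2(E)\le1$, then the Mordell--Weil rank and the analytic rank of $E$ both equal $r_2(E)$, and the Tate--Shafarevich group of $E$ is finite.
\end{enumerate}
\end{theorem}

The work of the previous section gives the following uniform result.

\begin{theorem}\label{uniform}
Let $E$ have a rational point of order two. Assume \eqref{range} and $\omega(N)=o(\log D)$, and let $d$ run over $0<|d|\le D$.
\begin{enumerate}
\item The number of $d$ with $r_2(E^d)\ge2$ and $\kappa(Ad)\le(\log\log D)^{2/3}$ is $o(D)$.
\item We have $\sum_dw(E^d)=o(D)$.
\item If $\omega(N)\le(\log D)^{1/3}$, then $\sum_d2^{r_2(E^d)}\ll D$ after $O(D(\log D)^{-c})$ values of $d$ are omitted. Here $c>0$ and the implied constants are absolute.
\end{enumerate}
\end{theorem}

\begin{proof}
We work in boxes satisfying \eqref{box}.

(1) Choose $P\ge P_0$ with $\omega(N)=o(\log P)$ and $\log P=o(\log D)$. Then $\sum_{P<p\le D}1/p\to\infty$. By the Tur\'an--Kubilius inequality, we may assume that the number of blocks above $P$ tends to infinity. By Lemma \ref{rare}, we may discard the $d$ that are exceptional for any curve isogenous to $E$.

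Fix $k$ and one of these curves. By Lemma \ref{cheb}, almost every $d$ has more than $k4^{k+2}$ admissible twisting primes above $P$. We prescribe which primes are admissible, freeze the superfluous ones, and apply Theorem \ref{moments}. Summing over the isogenous curves and using Lemma \ref{generic}, we find that the proportion of remaining $d$ with $r_2(E^d)\ge2$ is at most
\[
8\cdot 2^{k-3}C\cdot4^{-(k-2)}+o(1).
\]
Since $k$ is arbitrary, this proves (1).

(2) Join each box to its negative, and freeze all primes but one. Then $d=d_1p^*$, where $p^*=\pm p\equiv1\pmod4$, and $d_1=\pm d_0$ varies independently of $p$. If $N_1$ is the conductor of $E^{d_1}$, then $w(E^d)=(-N_1/p)\,w(E^{d_1})$. As $-N_1$ is not a square, Lemma \ref{cheb} gives the result.

(3) Take $P=P_0$. By \eqref{box} and Lemma \ref{cheb}, all but a proportion $O((\log D)^{-c})$ of the $d$ have more than $3\cdot4^5$ admissible twisting primes above $P_0$, for each isogenous curve. Now apply the first bound of Theorem \ref{moments}, and Lemma \ref{generic} with $k=3$.
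\end{proof}

We first apply this to a single curve.

\begin{theorem}\label{single}
Fix $\varepsilon>0$. Let $E/\QQ$ be a semistable elliptic curve of conductor $N$ with a rational point of order two, and let $D\ge N^\varepsilon$. For $r=0$ and $r=1$,
\[
\#\{0<|d|\le D:\ r_2(E^d)=r\}=\bigl(\tfrac12+o(1)\bigr)\,2D
\]
as $D\to\infty$, uniformly in $E$. The same holds for the Mordell--Weil rank and for the analytic rank. More generally, $E$ may have up to $\sqrt{\log\log D}$ primes of additive reduction.
\end{theorem}

\begin{proof}
Since $N\le D^{1/\varepsilon}$, condition \eqref{range} holds, and $\omega(N)\ll_\varepsilon\log D/\log\log D$. We have $\kappa(Ad)\le\kappa(d)+\omega(A)$. So Lemma \ref{kappa}, with $h=1$ and $X=D$, shows that $\kappa(Ad)\le(\log\log D)^{2/3}$ for almost all $d$. The theorem follows from Theorems \ref{uniform} and \ref{known}.
\end{proof}

\begin{cor}
A semistable elliptic curve over $\QQ$ of conductor $N$, with a rational point of order two, has quadratic twists of analytic rank $0$ and of analytic rank $1$ with $|d|\ll_\varepsilon N^\varepsilon$.
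\end{cor}

We next apply it to the fibers of a surface.

\begin{theorem}\label{family}
Fix $\varepsilon>0$ and an elliptic curve $\E$ over $\QQ(T)$ as in \eqref{surface}. Let $X\to\infty$, with $\exp((\log X)^\varepsilon)\le D\le X$. Then
\begin{equation}\label{main}
\sum_{0<|d|\le D}\ \sum_{|t|\le X}\Bigl|\rank \E^d_t(\QQ)-\frac{1-w(\E^d_t)}2\Bigr|=o(DX).
\end{equation}
The curves $\E_t^d$ of rank $0$ and those of rank $1$ each have density $1/2$, and the average rank tends to $1/2$. The same statements hold with $r_2$ in place of the rank.
\end{theorem}

\begin{proof}
Put $h=2b(a^2-4b)$ and $L=\log\log X$, so that $\varepsilon L\le\log\log D\le L$. The conductor of $\E_t$ is $X^{O(1)}$, so \eqref{range} holds. Its prime factors divide $h(t)$. We have the standard estimate
\begin{equation}\label{omega}
\Av_{d,t}\,\omega(dh(t))^2\ll L^2.
\end{equation}
Hence Theorem \ref{uniform}, including its third part, applies to $\E_t$ for all $t$ outside a proportion $O((\log D)^{-1/2})$. By Lemma \ref{kappa} and Theorem \ref{uniform}(1), the pairs with $r_2(\E_t^d)\ge2$ have density $o(1)$.

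We show that these pairs contribute $o(DX)$ to $\sum r_2(\E^d_t)$. Outside a set of pairs of density $O((\log D)^{-c})$, the mean square of $r_2$ is bounded, by Theorem \ref{uniform}(3). So the Cauchy--Schwarz inequality gives the claim there. On the omitted set we use the bound $r_2(\E^d_t)\ll\omega(dh(t))$, which comes from descent by $2$-isogeny. By \eqref{omega} and the Cauchy--Schwarz inequality, this set contributes $O(DXL(\log D)^{-c/2})=o(DX)$.

For all other pairs, Theorem \ref{known} shows that $r_2$ and the rank both equal $(1-w)/2$. This proves \eqref{main}. The remaining statements follow from Theorem \ref{uniform}(2).
\end{proof}

\begin{cor}\label{KMcor}
Suppose also that $\E$ is not constant over $\overline\QQ(T)$. Then, for all but $o(D)$ of the integers $0<|d|\le D$, the twist $\E^d$ satisfies the Kim--Murty formula
\[
\frac1{2X}\sum_{|t|\le X}\rank\E^d_t(\QQ)=\rank\E^d(\QQ(T))+\delta_X(\E^d)+o(1).
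\]
\end{cor}

\begin{proof}
The group $\E(\overline\QQ(T))$ is finitely generated, and $\E^d(\QQ(T))$ is its $\chi_d$-eigenspace. So $\E^d$ has generic rank zero unless $d$ lies in one of finitely many square classes. Now apply Markov's inequality to \eqref{main}.
\end{proof}

\section{Concluding remarks}

Theorem \ref{family} bears on the limit from which Kim and Murty started. For almost all of the curves $\E^d_t$, the analytic rank equals the Mordell--Weil rank and is at most one. For these curves, if $(\log x)^{-1}\sum_{p\le x}a_p\log p/p$ converges, then its limit is $1/2-\rank\E^d_t(\QQ)=w(\E_t^d)/2$.

\begin{remark}
We have not proved \eqref{KM} for a fixed surface. The set of $d$ omitted in Corollary \ref{KMcor} depends on $X$. Moreover, almost all of the twists have generic rank zero, so the corollary does not test the term $\rank\E(\QQ(T))$. The average over $d$ is needed to produce the cubes of Theorem \ref{cancel}.
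\end{remark}

\begin{remark}
The point of order two makes every cocycle factor through a pro-$2$ group with $O(\omega(Nd))$ generators. Without it, the number of data also involves the $2$-torsion of the class group of a cubic field. A bound $N^{o(1)}$ for this group is not known.
\end{remark}

\begin{remark}
The restriction on additive primes in Theorem \ref{single} is used only to bound $\kappa(Ad)$. In a family, Lemma \ref{kappa} makes it unnecessary. It would be interesting to remove it for individual curves.
\end{remark}

\end{document}
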